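\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\eqdef}{\stackrel{\scriptscriptstyle\rm def}{=}}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Rat}{Rat}
\def\bN{\mathbb{N}}\def\bZ{\mathbb{Z}}\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}\def\bC{\mathbb{C}}
\def\sph{\overline{\mathbb{C}}}
\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cS{\mathcal{S}}
\def\cX{\mathcal{X}}\def\cB{\mathcal{B}}\def\cU{\mathcal{U}}

\begin{document}

\title[Rigidity of the periodic Lyapunov spectrum]
{Rigidity of the periodic Lyapunov spectrum for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lyapunov exponents of periodic orbits determine every
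rational map that is not postcritically finite, up to an algebraic
correspondence and complex conjugation. For a general map the correspondence
is a M\"obius conjugacy, as conjectured by Ji and Xie.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a rational map $f\colon\sph\to\sph$ of degree $d\ge2$ with Julia set
$J$. The \emph{Lyapunov exponent} of a point $x$ is
\[
\chi(x)\eqdef\lim_{n\to\infty}\frac1n\log\,\lvert(f^n)'(x)\rvert,
\]
provided the limit exists. Gelfert, Przytycki, and Rams~\cite{GPR} computed
the size of the level sets $\cL(\alpha)=\{x\in J\colon\chi(x)=\alpha\}$ from
the pressure
\[
P_f(t)\eqdef\sup_\mu\Big(h_\mu(f)-t\int\log\,\lvert f'\rvert\,d\mu\Big),
\]
where $\mu$ runs over the invariant probability measures on $J$. Suppose that
$J$ is disjoint from every \emph{exceptional set}, that is, from every finite
set $\Sigma$ with $f^{-1}(\Sigma)\setminus\Crit(f)=\Sigma$. They showed that
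for $\alpha>0$
\begin{equation}\label{eq:GPR}
\dim_{\rm H}\cL(\alpha)=F_f(\alpha)\eqdef
\frac1\alpha\inf_{t\in\bR}\big(P_f(t)+t\alpha\big)
\end{equation}
if $F_f(\alpha)$ is finite, and that $\cL(\alpha)$ is empty otherwise.

This paper is about the inverse problem: how much of $f$ can be recovered
from its Lyapunov exponents? We use the exponents of periodic points. Let
$\Fix(f^n)$ be the list of the $d^n+1$ fixed points of $f^n$, repeated
according to multiplicity, and form the unordered lists
\[
\cS_n(f)\eqdef\big\{(f^n)'(p)\big\}_{p\in\Fix(f^n)},\qquad
\cX_n(f)\eqdef\big\{\chi(p)\big\}_{p\in\Fix(f^n)}.
\]
The sequence $\{\cS_n(f)\}_n$ is the \emph{multiplier spectrum}. We call
$\{\cX_n(f)\}_n$ the \emph{periodic Lyapunov spectrum}. It is equivalent to
what is also known as the length spectrum. The lists do not record which orbit
carries which number.

In fact, one real number for each period will be enough. Let $\Fix^*(f^n)$ be
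obtained from $\Fix(f^n)$ by deleting the superattracting points, and put
\[
\Lambda_n(f)\eqdef\sum_{p\in\Fix^*(f^n)}\chi(p).
\]

Different maps can have the same spectrum. M\"obius conjugate maps do, and so
do $U\circ V$ and $V\circ U$ for any non-constant rational functions $U$,
$V$. The map $\bar f(z)\eqdef\overline{f(\bar z)}$ has the same exponents as
$f$. Finally, the spectrum is constant along a family of flexible Latt\`es
maps, which are quotients of maps $z\mapsto kz+b$, $k\in\bZ$, on a varying
complex torus. The first two examples are instances of the following relation.
Two maps $f$ and $g$ are \emph{intertwined} if there are $m\ge1$ and an
irreducible algebraic curve $\Gamma\subset\sph\times\sph$, neither a vertical
nor a horizontal line, such that
\[
(f^m,g^m)(\Gamma)=\Gamma .
\]
A map is \emph{postcritically finite} if every critical point has a finite
orbit. Latt\`es maps are of this kind.

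Let us review the earlier work. The program of recovering a system from its
multifractal spectra was proposed by Barreira, Pesin, and
Schmeling~\cite{BPS}. When periodic orbits are matched by a given topological
conjugacy, rigidity theorems for rational maps were proved by Przytycki and
Urba\'nski~\cite{PU} and by Ji and Xie~\cite{JX1}. Without a matching, the
basic result is due to McMullen~\cite{McM}: apart from flexible Latt\`es maps,
only finitely many conjugacy classes share a multiplier spectrum. Ji and Xie
extended this to the periodic Lyapunov spectrum~\cite{JX1}. They then showed
that a general map is determined by its multiplier spectrum, and conjectured
that it is determined by its periodic Lyapunov spectrum up to complex
conjugation~\cite{JX2}.

These theorems do not say how two given maps with the same spectrum are
related. Pakovich~\cite{Pak1} asked whether, apart from Latt\`es maps,
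equality of multiplier spectra always comes from exchanging the factors of a
composition. The closest results we know of concern polynomials.
Zhang~\cite{Zha} proved that polynomials with the same multiplier spectrum are
intertwined, apart from isolated exceptions. Ji, Xie, and Zhang~\cite{JXZ2}
treated polynomials with algebraic coefficients and disconnected Julia sets.
In that class the exponent of the measure of maximal entropy already forces
$f$ to be intertwined with $g$ or $\bar g$.

Our main result requires no genericity, no hyperbolicity, and no arithmetic
hypothesis.

\begin{theorem}\label{main1}
Let $f$ and $g$ be rational maps of the same degree $d\ge2$, with $f$ not
postcritically finite. Let $E\subset\bN$ have positive upper density.
\begin{itemize}
\item[i)] If $\Lambda_n(f)=\Lambda_n(g)$ for all $n\in E$, then $f$ is
intertwined with $g$ or with $\bar g$. In particular, this holds if $f$ and
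$g$ have the same periodic Lyapunov spectrum.
\item[ii)] If $\cS_n(f)=\cS_n(g)$ for all $n\in E$, then $f$ is intertwined
with $g$.
\end{itemize}
\end{theorem}

The second result proves the conjecture of Ji and Xie in a stronger form,
which uses finitely many real numbers. Write $\Rat_d$ for the space of
rational maps of degree $d$.

\begin{theorem}\label{main2}
For every $d\ge2$ there are an integer $N$ and a proper Zariski closed set
$Z\subset\Rat_d$ with the following property. If $f\in\Rat_d\setminus Z$ and
$g\in\Rat_d$ satisfy
\[
\sum_{p\in\Fix(f^n)}\chi(p)=\sum_{p\in\Fix(g^n)}\chi(p)
\quad\text{ for }1\le n\le N,
\]
the value $-\infty$ being allowed, then $g$ is M\"obius conjugate to $f$ or to
$\bar f$.
\end{theorem}

Theorem~\ref{main1} is false for flexible Latt\`es maps, since two of them can
be intertwined only if their tori are isogenous. The other postcritically
finite maps can produce only finitely many counterexamples in each degree,
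when the whole spectrum is used.

\begin{theorem}\label{main3}
Fix $d\ge2$ and consider pairs of conjugacy classes of maps $f,g\in\Rat_d$,
neither of them a flexible Latt\`es map. For all but finitely many such pairs
with the same periodic Lyapunov spectrum, $f$ is intertwined with $g$ or with
$\bar g$. For all but finitely many such pairs with the same multiplier
spectrum, $f$ is intertwined with $g$.
\end{theorem}

We draw two further conclusions. Outside the classes of postcritically finite
and generalized Latt\`es maps, Pakovich's question has a positive answer up to
iteration (Corollary~\ref{cor:comp}). Moreover, the sums $\Lambda_n$ determine
the whole dimension spectrum~\eqref{eq:GPR} (Corollary~\ref{cor:dim}).

Some questions are left open. We do not know whether the exceptions in
Theorem~\ref{main3} exist; by Theorem~\ref{main1} both maps in such a pair
would be postcritically finite. We give no bound for $N$, and we do not remove
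the passage to iterates in Corollary~\ref{cor:comp}. Nor do we decide whether
the function $F_f$ alone determines $f$.

The idea of the proof is easiest to see for a monic polynomial with no finite
periodic critical point. Computing a resultant in two ways gives
\begin{equation}\label{eq:poly}
\prod_{f^n(p)=p}f'(p)=\pm\,d^{\,d^n}\prod_{f'(c)=0}\big(f^n(c)-c\big).
\end{equation}
This identity is classical, see for example~\cite{MV}. Potential-theoretic
versions are used to approximate the exponent of the measure of maximal
entropy~\cite{Oku}, and the link between multipliers and critical orbits is
also behind the characterization of postcritically finite maps
in~\cite{JXZ1}. We read~\eqref{eq:poly} as saying that equality of spectra
confines the joint orbit of all critical points of both maps to a
hypersurface. On the Zariski closure of that orbit the zeros coming from one
map must cancel those coming from the other, and this produces the curve
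$\Gamma$. The last step is in the spirit of the description of invariant
varieties by Medvedev and Scanlon~\cite{MS}, but it does not use that
description.

The plan is as follows. Section~\ref{sec:tools} collects the results we quote
and two lemmas on orbit closures. In Section~\ref{sec:prod} we
extend~\eqref{eq:poly} to all rational maps (Proposition~\ref{prop:prod}).
Section~\ref{sec:curve} contains the cancellation argument
(Proposition~\ref{prop:key}) and the proof of Theorem~\ref{main1}.
Theorems~\ref{main2} and~\ref{main3} are proved in Section~\ref{sec:moduli},
and the two corollaries in Section~\ref{sec:cons}.

\section{Tools from algebraic dynamics}\label{sec:tools}

Only Section~\ref{sec:orbit} is needed for Theorem~\ref{main1}.

\subsection{The moduli space}

The space $\Rat_d$ and its quotient $\cM_d$ by M\"obius conjugation are
irreducible affine varieties defined over $\bQ$, and $\dim\cM_d=2d-2$. We
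write $[f]$ for the class of $f$. The elementary symmetric functions
\[
\sigma_{n,j}(f),\qquad 0\le j\le d^n+1,
\]
of the list $\cS_n(f)$ are regular functions on $\cM_d$, defined over $\bQ$
(see~\cite[Chapter 4]{Sil}). The flexible Latt\`es maps form an algebraic
subset of $\cM_d$. Outside this subset the following two statements hold.
\begin{itemize}
\item[(M)] Only finitely many classes have a given multiplier
spectrum~\cite{McM}.
\item[(T)] Only countably many classes are postcritically finite. This follows
from Thurston's rigidity theorem~\cite{DH}.
\end{itemize}

\subsection{Invariant curves}

Suppose that $f$ and $g$ are intertwined by $\Gamma$, and let
$\widetilde\Gamma$ be the normalization of $\Gamma$. It is a compact Riemann
surface. The map $(f^m,g^m)$ and the two projections lift to non-constant
holomorphic maps $G\colon\widetilde\Gamma\to\widetilde\Gamma$ and
$h_1,h_2\colon\widetilde\Gamma\to\sph$ with
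\begin{equation}\label{eq:semi}
h_1\circ G=f^m\circ h_1,\qquad h_2\circ G=g^m\circ h_2 .
\end{equation}

A map $f$ is a \emph{generalized Latt\`es map} if there is an orbifold
structure $\nu\colon\sph\to\bN$, not identically $1$, such that
\[
\nu(f(z))=\nu(z)\gcd\big(\deg_zf,\nu(f(z))\big)\quad\text{ for all }z.
\]
An example is $z^rR(z)^s$ with $R$ rational, $s\ge2$, and $r,s$ coprime. We
use two theorems of Pakovich.
\begin{itemize}
\item[(P1)] For each $d\ge2$ there is a non-empty Zariski open set
$\cU\subset\Rat_d$ such that any two intertwined maps in $\cU$ are M\"obius
conjugate~\cite[Theorem 1.2]{Pak3}.
\item[(P2)] Let $f_1,f_2$ have degree at least two and not be generalized
Latt\`es maps. If $(f_1,f_2)$ leaves invariant an irreducible curve that is
neither vertical nor horizontal, then there are $s\ge1$ and rational functions
$X_i,Y_i$ with
\[
X_1\circ Y_1=f_1^s,\qquad X_2\circ Y_2=f_2^s,\qquad
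Y_1\circ X_1=Y_2\circ X_2,
\]
see~\cite[Theorem 1.1]{Pak2}.
\end{itemize}

\subsection{Orbit closures}\label{sec:orbit}

Let $\Phi$ be a morphism of a complex projective variety $X$ to itself, let
$\xi\in X$, and let $Y\subset X$ be Zariski closed. Bell, Ghioca, and
Tucker~\cite{BGT} proved that $\{n\colon\Phi^n(\xi)\in Y\}$ is the union of
finitely many arithmetic progressions and a set of density zero. This theorem
is used only to allow sets $E$ other than $\bN$.

\begin{lemma}\label{lem:orbit}
Given $m_0\ge1$, there are a multiple $m$ of $m_0$ and irreducible
subvarieties $V_r\subset X$, indexed by $r\in\bZ/m\bZ$, such that
\begin{itemize}
\item[i)] $\Phi(V_r)=V_{r+1}$, and $\Phi^n(\xi)\in V_n$ for all large $n$,
\item[ii)] if $A\subset\bN$ has positive upper density and consists of
integers congruent to $r$ modulo $m$, then no proper subvariety of $V_r$
contains $\Phi^n(\xi)$ for all $n\in A$.
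\end{itemize}
\end{lemma}

\begin{proof}
The Zariski closures of the tails of the orbit of $\xi$ decrease, so they are
eventually equal to a closed set $W$. The map $\Phi$ is continuous and closed,
hence $\Phi(W)=W$ and $\Phi$ permutes the irreducible components of $W$.
Choose a multiple $m$ of $m_0$ such that $\Phi^m$ fixes each component. Let
$V_r$ be the eventual value, as $n_0$ grows, of the closure of
\[
\{\Phi^n(\xi)\colon n\ge n_0,\ n\equiv r \bmod m\}.
\]
Then i) holds and $W=\bigcup_rV_r$. Each $V_r$ lies in a single component of
$W$, and each component lies in some $V_r$. So at least one $V_r$ is a
component of $W$. By i), all the $V_r$ are irreducible.

Suppose that a proper subvariety $Y\subset V_r$ violates ii). Apply the
theorem quoted above to $\Phi^m$. It shows that $Y$ contains $\Phi^n(\xi)$ for
all $n$ in an infinite progression $n_1+\ell m\bN$ with $n_1\equiv r$. A whole
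tail of the orbit in the class $r$ then lies in the closed set
$\bigcup_{0\le i<\ell}\Phi^{im}(Y)$. The dimension of this set is smaller than
that of $V_r$, which contradicts the definition of $V_r$.
\end{proof}

\begin{lemma}\label{lem:diff}
If $A\subset\bN$ has positive upper density, then so does $A\cap(A-k)$ for
infinitely many $k\ge1$.
\end{lemma}

\begin{proof}
Let $A$ have density $\delta>0$ along a sequence of intervals $[1,N_i]$. Fix
an integer $s>1/\delta$ and any $k_0\ge1$. Each of the sets $A-jk_0$,
$0\le j<s$, has density $\delta$ along the same intervals. So two of them
intersect in a set of positive upper density. This gives a suitable
$k\ge k_0$.
\end{proof}

\section{On the product of the multipliers}\label{sec:prod}

In this section $f$ is an arbitrary rational map of degree $d\ge2$. We choose
the coordinate so that $\infty$ is not periodic and is not of the form
$f^n(c)$ with $c$ critical and $n\ge0$. Only countably many choices of the
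point at infinity are excluded. Put
\[
\Pi_n(f)\eqdef\prod_{p\in\Fix^*(f^n)}f'(p).
\]
Along a cycle that is not superattracting, $f$ conjugates the germs of $f^n$
to one another, so the multiplicity is constant on the cycle. Thus $\Pi_n(f)$
is a product of multipliers of cycles. It is non-zero, it does not depend on
the coordinate, and
\begin{equation}\label{eq:Pi}
\Pi_n(f)^n=\prod_{p\in\Fix^*(f^n)}(f^n)'(p),\qquad
e^{2\Lambda_n(f)}=\Pi_n(f)\,\Pi_n(\bar f).
\end{equation}

\subsection{A formula in terms of critical orbits}

Let $\hat f\colon\bC^2\to\bC^2$ be a homogeneous polynomial lift of $f$ of
degree $d$, and write
\[
\hat f^n(z,1)=\big(A_n(z),B_n(z)\big),\qquad \hat f^n(1,0)=(a_n,b_n).
\]
Then $f^n=A_n/B_n$, and $b_n\ne0$ for $n\ge1$ because $\infty$ is not
periodic. Consequently
\begin{equation}\label{eq:H}
H_n(z)\eqdef zB_n(z)-A_n(z)=b_n\prod_{p\in\Fix(f^n)}(z-p).
\end{equation}
For a critical point $c$ put
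\[
\gamma_n(c)\eqdef
\begin{cases}
H_n(c)&\text{ if }f^n(c)\ne c,\\
B_n(c)&\text{ if }f^n(c)=c.
\end{cases}
\]
Let $S_n$ be the set of superattracting fixed points of $f^n$. They are simple
zeros of $H_n$. Products over critical points are always taken with
multiplicity.

\begin{proposition}\label{prop:prod}
There are a constant $K\ne0$ and numbers $\kappa_n\ne0$, depending on $n$ only
through the set $S_n$, such that for all $n\ge1$
\[
\Pi_n(f)=\kappa_n\,K^{d^{n-1}}\prod_{c\in\Crit(f)}\gamma_n(c).
\]
\end{proposition}

\begin{proof}
Since $\infty$ is neither fixed nor critical, we have $f'=W/B_1^2$, where
\[
W(z)=w\prod_{c}(z-c),\qquad B_1(z)=b_1\prod_u(z-u),\qquad w\ne0.
\]
Here $c$ runs over the $2d-2$ critical points and $u$ over the $d$ poles.

We begin with the denominator. By~\eqref{eq:H},
\[
\prod_{p\in\Fix(f^n)}B_1(p)=\pm\,b_1^{d^n+1}\,b_n^{-d}\prod_uH_n(u).
\]
For a pole $u$ we have
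$\hat f^n(u,1)=\hat f^{n-1}(A_1(u),0)=A_1(u)^{d^{n-1}}(a_{n-1},b_{n-1})$, and
hence
\[
H_n(u)=A_1(u)^{d^{n-1}}(ub_{n-1}-a_{n-1}).
\]
The second coordinate of the identity $\hat f(a_{n-1},b_{n-1})=(a_n,b_n)$
reads
\[
b_1\prod_u(a_{n-1}-ub_{n-1})=b_n.
\]
With $\rho\eqdef b_1^d\prod_uA_1(u)\ne0$ we obtain
\begin{equation}\label{eq:den}
\prod_{p\in\Fix(f^n)}B_1(p)^2=\rho^{2d^{n-1}}\,b_n^{2-2d}.
\end{equation}

We turn to the numerator. For every critical point $c$,
\[
b_n\prod_{p\in\Fix^*(f^n)}(c-p)\prod_{s\in S_n\setminus\{c\}}(c-s)
=\gamma_n(c).
\]
If $f^n(c)\ne c$, this is~\eqref{eq:H}. If $f^n(c)=c$, the left-hand side is
$H_n'(c)$. This equals $B_n(c)$, because $H_n(z)=B_n(z)(z-f^n(z))$ and
$(f^n)'(c)=0$. The number of critical points is even, so
\begin{equation}\label{eq:num}
\prod_{p\in\Fix^*(f^n)}W(p)=w^{d^n+1-\#S_n}\,b_n^{2-2d}
\prod_c\Big(\gamma_n(c)\prod_{s\in S_n\setminus\{c\}}\frac1{c-s}\Big).
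\end{equation}
When we divide~\eqref{eq:num} by~\eqref{eq:den}, the powers of $b_n$ cancel.
Restoring the factors $B_1(s)^2$, $s\in S_n$, we get the formula with
$K=w^d\rho^{-2}$ and
\[
\kappa_n=w^{1-\#S_n}\prod_{s\in S_n}B_1(s)^2
\prod_c\prod_{s\in S_n\setminus\{c\}}\frac1{c-s}.\qedhere
\]
\end{proof}

\subsection{Removing the dependence on the lift}

The numbers $\gamma_n(c)$ depend on the orbit of $(c,1)$ in $\bC^2$. By
comparing two periods we obtain a function of the point $f^n(c)$ alone. Let
$\Crit_\infty(f)$ be the list of critical points with infinite orbit. For
$c\in\Crit_\infty(f)$ and $k\ge1$ put
\[
\phi_{c,k}(z)\eqdef\frac{cB_k(z)-A_k(z)}{(c-z)^{d^k}}.
\]
This is a quotient of two forms of degree $d^k$. Its divisor on $\sph$ is
\begin{equation}\label{eq:div}
\operatorname{div}\phi_{c,k}=(f^k)^*[c]-d^k[c].
\end{equation}
Since $c$ is not periodic, $\phi_{c,k}$ is finite and non-zero at $f^n(c)$ for
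every $n\ge1$.

\begin{lemma}\label{lem:ratio}
There is $m_0\ge1$ such that for all $n\ge m_0$ and all positive multiples $k$
of $m_0$
\[
\frac{\Pi_{n+k}(f)}{\Pi_n(f)^{d^k}}
=C(k,n)\prod_{c\in\Crit_\infty(f)}\phi_{c,k}\big(f^n(c)\big),
\]
where $C(k,n)\ne0$ depends only on $k$ and on the residue of $n$ modulo $m_0$.
\end{lemma}

\begin{proof}
Choose $m_0$ such that $f^{2m_0}(c)=f^{m_0}(c)$ for every critical point $c$
with finite orbit. The periods of all superattracting cycles then divide
$m_0$, so $\kappa_n$ depends only on $n$ modulo $m_0$. The powers of $K$ in
Proposition~\ref{prop:prod} cancel in the quotient. By homogeneity,
\[
\hat f^{n+k}(c,1)=B_n(c)^{d^k}\,\hat f^k\big(f^n(c),1\big).
\]
For $c\in\Crit_\infty(f)$ this gives
$\gamma_{n+k}(c)/\gamma_n(c)^{d^k}=\phi_{c,k}(f^n(c))$.

Now let $c$ have a finite orbit. Then $z\eqdef f^n(c)=f^{n+k}(c)$ depends only
on $n$ modulo $m_0$. The quotient $\gamma_{n+k}(c)/\gamma_n(c)^{d^k}$ equals
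$B_k(z)(c-z)^{1-d^k}$ if $z\ne c$, and $B_k(z)$ if $z=c$. It is non-zero
because $f^k(z)\ne\infty$, and we absorb it into $C(k,n)$.
\end{proof}

\begin{remark}
For a postcritically finite map the product in Lemma~\ref{lem:ratio} is empty.
The sequence $\{\Lambda_n(f)\}_n$ then eventually satisfies a linear
recurrence, and our method gives no information about such maps.
\end{remark}

\section{From equal spectra to invariant curves}\label{sec:curve}

\subsection{Cancellation of divisors}

To treat a map and its complex conjugate at the same time, we allow a relation
among several maps.

\begin{proposition}\label{prop:key}
Let $f_1,\ldots,f_s$ be rational maps of degree $d\ge2$ and let
$e_1,\ldots,e_s$ be non-zero integers. Suppose that
\begin{equation}\label{eq:rel}
\prod_{i=1}^s\Pi_n(f_i)^{e_i}=1
\end{equation}
for all $n$ in a set $E$ of positive upper density. If $e_1>0$ and $f_1$ is
not postcritically finite, then $f_1$ is intertwined with some $f_j$ for which
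$e_j<0$.
\end{proposition}

\begin{proof}
Conjugating the maps separately changes neither the hypothesis nor the
conclusion. So we may assume that each $f_i$ is normalized as in
Section~\ref{sec:prod}. Let $m_0$ be a common multiple of the integers that
Lemma~\ref{lem:ratio} provides for these maps.

Let $I$ be the finite set of pairs $\iota=(i,c)$, where $c$ is a critical
point of $f_i$ with infinite orbit. For such a pair write $f_\iota=f_i$,
$c_\iota=c$, and
\[
e_\iota\eqdef e_i\,(\deg_cf_i-1).
\]
Let $\phi_{\iota,k}$ be the function $\phi_{c,k}$ associated with $f_i$. By
hypothesis $I$ contains a pair $\iota_0=(1,c_0)$, and $e_{\iota_0}>0$. On
$X\eqdef\sph^{\,I}$, with coordinates $x_\iota$, consider the morphism and the
point
\[
\Phi\big((x_\iota)_\iota\big)\eqdef\big(f_\iota(x_\iota)\big)_\iota,
\qquad \xi\eqdef(c_\iota)_\iota .
\]
Let $m$ and $V_r$ be given by Lemma~\ref{lem:orbit}. Choose a residue $r$ such
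that
\[
A\eqdef\{n\in E\colon n\equiv r\bmod m\}
\]
has positive upper density, and put $V\eqdef V_r$. Then $\Phi^m(V)=V$. Every
$c_\iota$ has an infinite orbit, so no coordinate $x_\iota$ is constant on
$V$. By Lemma~\ref{lem:diff} there is an infinite set $\mathcal K\subset\bN$
such that $A\cap(A-k)$ has positive upper density for all $k\in\mathcal K$.
All these $k$ are multiples of $m$.

\smallskip
\emph{Step 1. An identity of divisors.} Fix $k\in\mathcal K$. Since the
coordinates are non-constant,
\[
\Psi_k\eqdef\prod_{\iota\in I}\phi_{\iota,k}(x_\iota)^{e_\iota}
\]
is a well-defined non-zero rational function on $V$. For large
$n\in A\cap(A-k)$, the relation~\eqref{eq:rel} holds at both $n$ and $n+k$.
By Lemma~\ref{lem:ratio}, the function $\Psi_k$ is regular at $\Phi^n(\xi)$
and its value there does not depend on $n$. By Lemma~\ref{lem:orbit} ii) these
points are Zariski dense in $V$. Hence $\Psi_k$ is constant.

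Let $\widetilde V$ be the normalization of $V$. It is an irreducible normal
projective variety, and each coordinate gives a surjective morphism
$x_\iota\colon\widetilde V\to\sph$. The divisor of $\Psi_k$ on $\widetilde V$
is zero. By~\eqref{eq:div} this means that
\begin{equation}\label{eq:cancel}
\sum_{\iota\in I}e_\iota\;x_\iota^*\big((f_\iota^k)^*[c_\iota]\big)
=d^k\sum_{\iota\in I}e_\iota\;x_\iota^*[c_\iota]
\qquad\text{ for every }k\in\mathcal K.
\end{equation}
The support of the right-hand side does not depend on $k$.

\smallskip
\emph{Step 2. Common fibers of two coordinates.} For $k\in\mathcal K$ choose
$z_k\in f_1^{-k}(c_0)$. These points are pairwise distinct, because $c_0$ is
not periodic. Choose an irreducible component $D_k$ of the fiber
$x_{\iota_0}^{-1}(z_k)$. The $D_k$ are pairwise distinct prime divisors of
$\widetilde V$. So, for all but finitely many $k$, the divisor $D_k$ does not
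occur on the right-hand side of~\eqref{eq:cancel}.

On the left-hand side, the term $\iota_0$ contains $D_k$ with a positive
coefficient. Every term with $e_\iota>0$ is effective. Therefore $D_k$ also
occurs in a term with $e_\iota<0$. For that index, $x_\iota$ maps $D_k$ into
the finite set $f_\iota^{-k}(c_\iota)$, and so it is constant on $D_k$. As $I$
is finite, a single index $\iota_1=(j,c_1)$ with $e_j<0$ serves for infinitely
many $k$. Thus the morphism
\[
\pi\eqdef(x_{\iota_0},x_{\iota_1})\colon\widetilde V\to\sph\times\sph
\]
maps infinitely many prime divisors to points.

\smallskip
\emph{Step 3. The curve.} Suppose that $\pi$ is surjective. Then over a
non-empty Zariski open set $O\subset\sph\times\sph$ all fibers of $\pi$ have
dimension $\dim V-2$. Every divisor that is mapped to a point must lie in the
proper closed subset $\widetilde V\setminus\pi^{-1}(O)$. But a proper closed
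subset contains only finitely many prime divisors. This contradicts Step 2.

Hence $\Gamma\eqdef\pi(\widetilde V)$ is a proper irreducible subvariety of
$\sph\times\sph$. Neither coordinate is constant on it, so it is a curve that
is neither vertical nor horizontal. Finally, $\Phi^m(V)=V$ gives
$(f_1^m,f_j^m)(\Gamma)=\Gamma$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{main1}]
Under the hypothesis of i), formula~\eqref{eq:Pi} gives
\[
\Pi_n(f)\,\Pi_n(\bar f)\,\Pi_n(g)^{-1}\,\Pi_n(\bar g)^{-1}=1
\quad\text{ for }n\in E.
\]
By Proposition~\ref{prop:key}, $f$ is intertwined with $g$ or with $\bar g$.

Under the hypothesis of ii), formula~\eqref{eq:Pi} shows that
$\Pi_n(f)/\Pi_n(g)$ is a root of unity for every $n\in E$. Normalize both maps
as in Section~\ref{sec:prod}. By Proposition~\ref{prop:prod} and its proof,
all these quotients belong to the field generated over $\bQ$ by the
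coefficients of the lifts, the poles, and the critical points of $f$ and $g$.
A finitely generated field contains only finitely many roots of unity. So
there is $q\ge1$ with
\[
\Pi_n(f)^q\,\Pi_n(g)^{-q}=1\quad\text{ for }n\in E,
\]
and Proposition~\ref{prop:key} shows that $f$ is intertwined with $g$.
\end{proof}

\section{Rigidity in the moduli space}\label{sec:moduli}

\subsection{General maps}

We first compare the multipliers of intertwined maps.

\begin{lemma}\label{lem:mult}
If $f$ and $g$ are intertwined, then every multiplier of $f$ is algebraic over
the field generated by the multipliers of $g$.
\end{lemma}

\begin{proof}
We use~\eqref{eq:semi}. Let $p$ be a periodic point of $f$. An iterate of $G$
maps the finite non-empty set $h_1^{-1}(p)$ into itself. So this set contains
a point $y$ with $G^\ell(y)=y$ for some $\ell\ge1$. Put $\eta=(G^\ell)'(y)$,
and let $k_i$ be the local degree of $h_i$ at $y$. Comparing the terms of
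order $k_i$ at $y$ in the iterated relations~\eqref{eq:semi}, we find
\[
(f^{m\ell})'(p)=\eta^{k_1},\qquad (g^{m\ell})'(h_2(y))=\eta^{k_2}.
\]
So a positive power of the multiplier of $p$ is a power of a multiplier
of~$g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Put $\sigma_n\eqdef\sigma_{n,d^n+1}$. The sum of $\chi(p)$ over $\Fix(f^n)$ is
$\frac1n\log\,\lvert\sigma_n(f)\rvert$. Regard $\Rat_d\times\Rat_d$ as a real
affine variety. The equations
\begin{equation}\label{eq:sigma}
\lvert\sigma_n(f)\rvert^2=\lvert\sigma_n(g)\rvert^2,\qquad n\ge1,
\end{equation}
are polynomial. By the Hilbert basis theorem there is $N$ such that the first
$N$ of them imply all the others. Let $\cB$ be the set of those $f$ for which
\eqref{eq:sigma} has a solution $g$ that is conjugate neither to $f$ nor to
$\bar f$. By the Tarski--Seidenberg theorem, $\cB$ is semialgebraic. We have
to show that it lies in a proper complex subvariety of $\Rat_d$.

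Let $\Bbbk\subset\bC$ be a countable algebraically closed field over which the
set $\cU$ in (P1) is defined. Call $f$ \emph{generic} if $[f]$ lies in no
proper subvariety of $\cM_d$ defined over $\Bbbk$. Equivalently, the field
$\Bbbk([f])$ has transcendence degree $2d-2$ over $\Bbbk$. A generic map is
conjugate to a map in $\cU$.

Moreover, all critical orbits of a generic map are infinite. Indeed, for $i<j$
the existence of a critical point with $f^i(c)=f^j(c)$ is a closed condition
defined over $\bQ$. It fails for the map
\[
z\mapsto\Big(\frac{z+a}{1+az}\Big)^d,\qquad 0<a<1,
\]
whose critical values $0$ and $\infty$ have strictly monotone real orbits.

\smallskip
\noindent\textbf{Claim:} No generic map belongs to $\cB$.
\smallskip

Let $f$ be generic and let $g$ satisfy~\eqref{eq:sigma}. All $\sigma_n(f)$ are
non-zero, hence so are all $\sigma_n(g)$. Therefore
$\Lambda_n(f)=\Lambda_n(g)$ for every $n$. By Theorem~\ref{main1}, after
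replacing $g$ by $\bar g$ if necessary, $f$ and $g$ are intertwined.

By (M), the class $[f]$ is an isolated point of the set of classes with its
multiplier spectrum. So $\Bbbk([f])$ is algebraic over the field generated
over $\Bbbk$ by the multipliers of $f$. By Lemma~\ref{lem:mult} these are
algebraic over the field generated by the multipliers of $g$, which in turn
are algebraic over $\Bbbk([g])$. Thus $\Bbbk([g])$ has transcendence degree
$2d-2$, that is, $g$ is generic as well. By (P1) the two maps are conjugate.
This proves the claim.

It follows that $\cB$ is covered by countably many proper complex subvarieties
of $\Rat_d$. Being semialgebraic, $\cB$ is a finite union of connected real
analytic submanifolds. For each of these, Baire's theorem shows that one of
the subvarieties contains a non-empty open subset of it. By analytic
continuation, that subvariety contains the whole submanifold. We let $Z$ be
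the union of the finitely many subvarieties selected in this way.
\end{proof}

\subsection{Finiteness of the set of exceptions}

\begin{proof}[Proof of Theorem~\ref{main3}]
We begin with the periodic Lyapunov spectrum. Let $\cB\subset\cM_d\times\cM_d$
now denote the set of exceptional pairs. So for $([f],[g])\in\cB$ the spectra
agree, neither map is a flexible Latt\`es map, and $f$ is intertwined neither
with $g$ nor with $\bar g$.

Suppose that $\cB$ is infinite. Regard $\cM_d\times\cM_d$ as a real affine
variety. The real Zariski closure of $\cB$ has an irreducible component $Y$ of
positive dimension, and $\cB\cap Y$ is Zariski dense in $Y$. Call a subset of
$Y$ \emph{small} if it is contained in a countable union of proper real
algebraic subsets of $Y$. These subsets have smaller dimension than $Y$, so
$Y$ itself is not small. We make three observations.

First, the pairs in $Y$ for which $f$ is intertwined with $g$ or $\bar g$, or
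for which one map is a flexible Latt\`es map, form a small set. To see this,
fix $m$ and the bidegree of $\Gamma$. By Chevalley's theorem, the pairs
intertwined with these data form a constructible set. So the set in question
is a countable union of Boolean combinations of real algebraic sets, each of
them disjoint from $\cB$. If one of them were Zariski dense in $Y$, it would
contain a non-empty Zariski open subset of $Y$, and it would meet $\cB$.

Second, by (T) the pairs of postcritically finite maps, neither of them a
flexible Latt\`es map, form a countable set. Its intersection with $Y$ is
small.

Third, we have $\Lambda_n(f)=\Lambda_n(g)$ for all $n$ outside a small subset
of $Y$. To see this, fix $n$. Let $j$ be the largest index such that
$\sigma_{n,j}(f)$ or $\sigma_{n,j}(g)$ does not vanish identically on $Y$. At
each point of $Y$, both $\cS_n(f)$ and $\cS_n(g)$ have at most $j$ non-zero
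entries. Hence $\lvert\sigma_{n,j}\rvert$ is the product of the $j$ largest
moduli of the entries. So the equation
\[
\lvert\sigma_{n,j}(f)\rvert^2=\lvert\sigma_{n,j}(g)\rvert^2
\]
holds on $\cB\cap Y$, and therefore on all of $Y$. Outside the proper
algebraic subset where both sides vanish, it says that
$\Lambda_n(f)=\Lambda_n(g)$.

Choose a point of $Y$ outside these three small sets. The two maps have the
same sums $\Lambda_n$, at least one of them is not postcritically finite, and
$f$ is intertwined neither with $g$ nor with $\bar g$. This contradicts
Theorem~\ref{main1}~i), applied with the roles of $f$ and $g$ exchanged if
necessary.

For the multiplier spectrum we argue in the same way, omitting $\bar g$ and
using Theorem~\ref{main1}~ii). The third observation is then replaced by the
fact that all the equations $\sigma_{n,j}(f)=\sigma_{n,j}(g)$ hold on $Y$.
\end{proof}

\section{Consequences}\label{sec:cons}

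\subsection{Exchanging the factors of a composition}

Away from generalized Latt\`es maps we obtain a necessary and sufficient
condition.

\begin{corollary}\label{cor:comp}
Let $f,g\in\Rat_d$. Suppose that $f$ is not postcritically finite and that no
iterate of $f$ or $g$ is a generalized Latt\`es map. The following are
equivalent:
\begin{itemize}
\item[i)] $\Lambda_n(f)=\Lambda_n(g)$ for all $n$ in a set of positive upper
density,
\item[ii)] there is $k\ge1$ such that $\cX_n(f)=\cX_n(g)$ for all multiples
$n$ of $k$,
\item[iii)] there are $k\ge1$ and rational functions $U$, $V$ such that
$U\circ V=f^k$ and $V\circ U$ equals $g^k$ or $\bar g^k$.
\end{itemize}
\end{corollary}

\begin{proof}
Clearly ii) implies i). Assume i). By Theorem~\ref{main1}, after replacing $g$
by $\bar g$ if necessary, $(f^m,g^m)$ leaves invariant a curve that is neither
vertical nor horizontal. Apply (P2) to $f^m$ and $g^m$, and put
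$U=X_1\circ Y_2$ and $V=X_2\circ Y_1$. Then
\[
U\circ V=X_1\circ(Y_1\circ X_1)\circ Y_1=f^{2ms},\qquad
V\circ U=X_2\circ(Y_2\circ X_2)\circ Y_2=g^{2ms},
\]
which is iii).

That iii) implies ii) is well known~\cite{Pak1}. The map $V$ is a bijection
from the fixed points of $(U\circ V)^n$ to those of $(V\circ U)^n$, and it
preserves multipliers by the chain rule. If the multiplier is zero, both fixed
points are simple. Otherwise $V$ is a local conjugacy, so the multiplicities
agree as well.
\end{proof}

\subsection{The dimension spectrum}

We return to the level sets of~\cite{GPR}.

\begin{corollary}\label{cor:dim}
Let $f,g\in\Rat_d$, with $f$ not postcritically finite, and suppose that
neither Julia set meets an exceptional set of its map. If
$\Lambda_n(f)=\Lambda_n(g)$ for all $n$ in a set of positive upper density,
then $P_f=P_g$. Consequently, for every $\alpha>0$ the sets $\cL(\alpha)$ of
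$f$ and of $g$ have the same Hausdorff dimension.
\end{corollary}

\begin{proof}
Since $P_{\bar g}=P_g$, Theorem~\ref{main1} allows us to
assume~\eqref{eq:semi}. That relation is symmetric in $f$ and $g$, so it
suffices to show $P_g(t)\ge P_f(t)-\varepsilon$ for all $t\in\bR$ and
$\varepsilon>0$.

By~\cite[Proposition 1]{GPR}, the pressure of $f$ is approximated by the
pressures of transitive uniformly expanding Cantor repellers for iterates of
$f$. Take an equilibrium state on such a repeller, and pass to a further
iterate and an ergodic component. We obtain a multiple $\ell$ of $m$ and a
non-atomic ergodic $f^\ell$-invariant measure $\mu$, carried by a compact
uniformly expanding set, such that
\[
h_\mu(f^\ell)-t\int\log\,\lvert(f^\ell)'\rvert\,d\mu
\ge\ell\big(P_f(t)-\varepsilon\big).
\]
Put $T=G^{\ell/m}$. Choose an ergodic $T$-invariant measure $\nu$ with
$(h_1)_*\nu=\mu$, and let $\mu'=(h_2)_*\nu$. The maps $h_1$ and $h_2$ are
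boundedly finite-to-one. So the three measures are non-atomic and have the
same entropy.

Fix a smooth conformal metric on $\widetilde\Gamma$. The functions
$u_i=\log\,\lvert h_i'\rvert$ are finite $\nu$-almost everywhere, and
\begin{align*}
u_1\circ T-u_1&=\log\,\lvert(f^\ell)'\rvert\circ h_1-\log\,\lvert T'\rvert,\\
u_2\circ T-u_2&=\log\,\lvert(g^\ell)'\rvert\circ h_2-\log\,\lvert T'\rvert .
\end{align*}
By the Birkhoff and Poincar\'e theorems, a measurable coboundary with an
integrable positive or negative part has integral zero. The first coboundary
is bounded below on the support of $\nu$. Hence $\log\,\lvert T'\rvert$ is
integrable, and its integral is the exponent of $\mu$. The second coboundary
then has an integrable positive part, so $\mu'$ has the same exponent.

This exponent is positive, so $\mu'$ is carried by the Julia set of $g$.
Averaging $\mu'$ over $g^0,\ldots,g^{\ell-1}$ gives
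$P_g(t)\ge P_f(t)-\varepsilon$. The last assertion follows
from~\eqref{eq:GPR}.
\end{proof}

\end{document}
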